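\documentclass{amsart}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section} \numberwithin{thm}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\np}{\nabla^{\perp}_{\omega}}

\begin{document}

\title[The sharp range for the cubic wave equation on $\T^{2}$]
{On the flux through null planes and the sharp range of global well-posedness
for the defocusing cubic wave equation on $\T^{2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ solve
\begin{align*}
\partial_{tt} u - \Delta u = -u^{3}
\end{align*}
with real data in $H^{s}(\T^{2}) \times H^{s-1}(\T^{2})$. We show that this problem is globally well-posed, with polynomial bounds, for every $s > \frac14$, and that norm inflation occurs for every $s \leq \frac14$. Global existence was known for $s > \frac25$ \cite{roy}. The main tool is an $L^{2}$ estimate for the product of a free wave with a function whose energy flux through all null planes is bounded. The same proof gives global well-posedness on $\R^{2}$ for $s > \frac14$, and on $\T^{3}$ and $\R^{3}$ for $s > \frac12$, with no symmetry assumption.
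\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy problem for the defocusing cubic wave equation
\begin{equation}
\partial_{tt} u - \Delta u = -u^{3}
\label{NLW}
\end{equation}
on $\T^{2}$, where $\T^{d} := \R^{d}/(2\pi\mathbb{Z})^{d}$. The value of the period plays no role, by scaling. All solutions are real. We write $u[t] := (u(t),\partial_{t}u(t))$ and take $u[0]$ in the Sobolev space $\HH^{s} := H^{s} \times H^{s-1}$.

For $s > \frac14$ the Strichartz estimates produce a local solution whose lifespan is bounded below in terms of $\|u[0]\|_{\HH^{s}}$ (see \cite{linsog} and Appendix \ref{App}). For $s \geq 1$ this solution is global, because
\begin{equation*}
E(u[t]) := \int \frac12 (\partial_{t}u)^{2} + \frac12 |\nabla u|^{2} + \frac14 u^{4} \, dx
\end{equation*}
is finite and conserved. Below the energy space, global existence was obtained by Bourgain \cite{bourg} for $s \geq \frac12$. Roy \cite{roy} reached $s > \frac25$ by combining the $I$-method \cite{ckstt} with the potential part of the energy and a linear-nonlinear decomposition. We cover the whole range of the local theory.

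\begin{thm}
\label{Thm:Main}
Let $\frac14 < s < 1$. For all data in $\HH^{s}(\T^{2})$ the solution of \eqref{NLW} is global. There are constants $C$ and $K$, depending only on $s$, such that for all $T>0$
\begin{equation}
\sup_{|t| \leq T} \|u[t]\|_{\HH^{s}} \leq C \left( 1 + T + \|u[0]\|_{\HH^{s}} \right)^{K}.
\label{Poly}
\end{equation}
The solution map from $\HH^{s}$ to $C([-T,T];\HH^{s})$ is Lipschitz on bounded sets.
\end{thm}

Uniqueness is understood locally in time, in the Strichartz class $S^{s}$ of Section \ref{Sec:Not}. The range of $s$ cannot be enlarged downwards, not even to the endpoint.

\begin{thm}
\label{Thm:Ill}
Let $s \leq \frac14$. There are smooth solutions $u^{(L)}$ of \eqref{NLW} on $\T^{2}$ and times $t_{L} \to 0$ such that, as $L \to \infty$,
\begin{equation*}
\|u^{(L)}[0]\|_{\HH^{s}} \to 0 \quad \text{and} \quad \|u^{(L)}[t_{L}]\|_{\HH^{s}} \to \infty.
\end{equation*}
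\end{thm}

Thus \eqref{NLW} is globally well-posed in $\HH^{s}(\T^{2})$ if and only if $s > \frac14$. Norm inflation was known for $s<0$ \cite{cct,oot,fo}. For $0<s<\frac14$, the classical examples \cite{linsog} are Lorentz transforms of solutions that blow up, so they require the focusing sign.

The proof of Theorem \ref{Thm:Main} needs very few changes in dimension three, and we treat both dimensions together.

\begin{thm}
\label{Thm:Other}
The conclusions of Theorem \ref{Thm:Main} also hold on $\R^{2}$ for $\frac14 < s < 1$, and on $\T^{3}$ and $\R^{3}$ for $\frac12 < s < 1$.
\end{thm}

\begin{rem}
On $\R^{3}$ the exponent $\frac12$ is critical for scaling. Global existence for general data was known for $s > \frac34$ \cite{kpv,gp} and then for $s > \frac{13}{18}$ \cite{roy3}. For radial data Dodson obtained $s > \frac12$ \cite{dod1} and $s = \frac12$ \cite{dod2}. The nonradial result for $s > \frac12$ is anticipated, without proof, in \cite{suzhao}. We prove nothing about $s=\frac12$ in dimension three, or about scattering.
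\end{rem}

Here is an informal account of the proof in dimension two, together with the plan of the paper. Split $u = v+w$ at a frequency $N$, so that the low frequency part $v$ has energy $E \lesssim N^{2(1-s)}$. The main term in the equation for $w$ is $3v^{2}w$. In \cite{roy} it is estimated through bounds on $v$ at fixed times, and this forces a partition into short time intervals. But the energy also controls the flux of $v$ through each null plane. Interpolating between the kinetic and the potential parts of this flux gives $\int v^{2} \, dt \lesssim E^{2/3}$ along each light ray of length one. A wave of frequency $N$ should therefore be barely affected by $v$ if $E^{2/3} \ll N$, which is exactly the condition $s > \frac14$.

Section \ref{Sec:Strat} sets up a continuity argument for the energy and the flux together. In Section \ref{Sec:Bounds} we turn the heuristic above into a bilinear estimate, Proposition \ref{Prop:Bil}, which is the main new ingredient. Section \ref{Sec:Prelim} compares the mollified energy with Sobolev norms. Theorems \ref{Thm:Main} and \ref{Thm:Other} are proved in Section \ref{Sec:Global}, and Theorem \ref{Thm:Ill} in Section \ref{Sec:Ill}.

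\begin{rem}
Several ideas come from earlier work. The frequency splitting and the mollified energy are those of \cite{bourg,ckstt}, and the importance of the potential energy for this problem was pointed out in \cite{roy}. Pairing a plane wave decomposition with norms on null hypersurfaces is a device of Tataru \cite{tataru} and of Klainerman and Rodnianski \cite{kr}. The angular Whitney decomposition is as in \cite{tvv}, and the weighted energy identity is a planar version of Alinhac's \cite{alinhac}. The induction on frequency follows Dodson's long-time Strichartz estimates, see \cite{dod1}. The closest overall scheme is that of Su and Zhao \cite{suzhao} for the cubic Schr\"odinger equation on $\R^{3}$, which also combines long-time bilinear bounds, a band-limited directional weight and a recurrence in frequency. Their bilinear bound rests on the different speeds of high and low frequencies, which has no counterpart for \eqref{NLW}. Finally, Theorem \ref{Thm:Ill} uses a transfer from high to low frequencies, as in \cite{bt}, and a logarithmic divergence along a light ray, in the spirit of \cite{lindblad}.
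\end{rem}

\section{Notation}
\label{Sec:Not}

Throughout, $d \in \{2,3\}$, $\Box := \partial_{tt} - \Delta$, $D := \sqrt{-\Delta}$, $\dot{\HH}^{s} := \dot H^{s} \times \dot H^{s-1}$, and
\begin{equation*}
\sigma := \frac{d-1}{4}, \qquad \nu := \frac{d-2}{4}.
\end{equation*}
We use the classical fact that smooth data, compactly supported or periodic, give global smooth solutions of \eqref{NLW} with finite speed of propagation \cite{sogge}.

Fix a smooth radial $\phi$ with $0 \leq \phi \leq 1$, equal to $1$ for $|\xi| \leq 1$ and to $0$ for $|\xi| \geq 2$. Let $P_{\leq M}$ have symbol $\phi(\xi/M)$, and put $P_{>M} := 1 - P_{\leq M}$, $P_{M} := P_{\leq M} - P_{\leq M/2}$. Sums over frequencies are over powers of $2$. We set
\begin{equation*}
f_{M} := P_{M}f, \qquad \vec f_{M} := (f_{M}, M^{-1}\partial_{t}f_{M}).
\end{equation*}

Space-time norms are taken over $0 \leq t \leq T$. Define
\begin{equation*}
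\begin{array}{llll}
Z := L^{12}_{t}L^{3}_{x}, & Z_{*} := L^{4}_{t}L^{\infty}_{x}, & Z_{*}' := L^{4/3}_{t}L^{1}_{x} & \text{if } d=2, \\[2pt]
Z := L^{4}_{t,x}, & Z_{*} := L^{4}_{t,x}, & Z_{*}' := L^{4/3}_{t,x} & \text{if } d=3.
\end{array}
\end{equation*}
H\"older's inequality gives, for every $M>0$,
\begin{align}
\|f\|_{Z} &\leq M^{\sigma} \left( \|f\|_{L^{\infty}_{t}L^{2}_{x}} + M^{\sigma-1}\|f\|_{Z_{*}} \right), \label{Interp} \\
\|f_{1}f_{2}f_{3}\|_{Z_{*}'} &\leq T^{\frac{3-d}{2}} \|f_{1}\|_{Z}\|f_{2}\|_{Z}\|f_{3}\|_{Z}. \label{Holder}
\end{align}
We need the Strichartz estimates only at a single frequency, where the pair $(4,\infty)$ is allowed in dimension two \cite[Theorem 1.2]{kt}.

\begin{prop}
On $\R^{d}$, uniformly in $M$ and $T$,
\begin{gather}
\|e^{\pm itD}g_{M}\|_{Z_{*}} \lesssim M^{1-\sigma}\|g_{M}\|_{L^{2}}, \label{Str1} \\
\|\vec f_{M}\|_{L^{\infty}_{t}L^{2}_{x}} + M^{\sigma-1}\|\vec f_{M}\|_{Z_{*}} \lesssim \|\vec f_{M}(0)\|_{L^{2}} + M^{-\sigma}\|\Box f_{M}\|_{Z_{*}'}. \label{Str2}
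\end{gather}
The same holds on $\T^{d}$ when $M \geq 1$ and $T \leq 1$.\footnote{In this range the dispersive estimate passes to the torus by Poisson summation.}
\end{prop}

For $T \leq 1$ we also use inhomogeneous norms. Let $\Delta_{0} := P_{\leq 1}$, $\Delta_{j} := P_{2^{j}}$ for $j \geq 1$, and
\begin{equation*}
\|f\|_{(j)} := \|\Delta_{j}f[t]\|_{L^{\infty}_{t}\HH^{\sigma}} + 2^{j(2\sigma-1)}\|\Delta_{j}f\|_{Z_{*}}, \qquad
\|f\|_{S^{s}}^{2} := \sum_{j \geq 0} 2^{2j(s-\sigma)}\|f\|_{(j)}^{2}.
\end{equation*}
The space $S^{s}$ consists of the $f$ with $f[\cdot] \in C([0,T];\HH^{s})$ and $\|f\|_{S^{s}} < \infty$. By \eqref{Interp} and \eqref{Str2}, or by Bernstein's inequality if $j=0$,
\begin{equation}
\|\Delta_{j}f\|_{Z} \lesssim \|f\|_{(j)} \lesssim \|\Delta_{j}f[0]\|_{\HH^{\sigma}} + \|\Delta_{j}\Box f\|_{Z_{*}'}.
\label{Str3}
\end{equation}
For $j \geq 4$ the operator $\Delta_{j}$ annihilates $\prod_{i=1}^{3} P_{\leq 2^{j-4}}f_{i}$. Hence \eqref{Holder} gives, for all $j \geq 0$,
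\begin{equation}
\|\Delta_{j}(f_{1}f_{2}f_{3})\|_{Z_{*}'} \lesssim \sum_{i=1}^{3} \Big( \prod_{l \neq i}\|f_{l}\|_{Z} \Big) \sum_{k \geq j-3}\|f_{i}\|_{(k)}.
\label{Tri}
\end{equation}

\section{General strategy}
\label{Sec:Strat}

We work on $\R^{d}$ with $\sigma < s < 1$, and return to the torus in Subsection \ref{Sub:End}. For $N \geq 1$ our mollified energy is
\begin{equation*}
\EE_{N}(u[t]) := E(P_{\leq N}u[t]) + N^{2(1-s)}\|P_{>N}u[t]\|_{\dot{\HH}^{s}}^{2}.
\end{equation*}
Scaling reduces matters to $N=1$, a small mollified energy and a long time interval. Global existence will follow from the next statement.

\begin{prop}
\label{Prop:Main}
Let $A > 1$, with $A<4$ if $d=2$. There are $\epsilon_{0}, C>0$, depending only on $d$, $s$ and $A$, with the following property. If $0<\epsilon \leq \epsilon_{0}$ and $u$ solves \eqref{NLW} with data in $C^{\infty}_{c}(\R^{d})$ such that $\EE_{1}(u[0]) \leq \epsilon^{2}$, then
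\begin{equation*}
\EE_{1}(u[t]) \leq C\epsilon^{2} \quad \text{for } 0 \leq t \leq \epsilon^{-A}.
\end{equation*}
\end{prop}

In its proof $0 < T \leq \epsilon^{-A}$, and implicit constants depend only on $d$, $s$ and $A$. Define a small parameter $\delta$ by
\begin{equation*}
\delta^{3} := \epsilon^{\frac{4-A}{3}} \ \text{ if } d=2, \qquad \delta^{3} := \epsilon \ \text{ if } d=3.
\end{equation*}
In both cases
\begin{equation}
\epsilon \leq \delta^{3}, \qquad T^{\frac{3-d}{2}}\epsilon^{2} \leq \delta^{3}, \qquad \delta \log(2+T) \lesssim 1.
\label{Delta}
\end{equation}
Fix an integer $k_{0} = k_{0}(d,A)$ such that $\delta^{2k_{0}} \leq \epsilon^{A}$, and let $M_{0} := 8^{-k_{0}-1}$. Only frequencies $M \geq M_{0}$ will be estimated. Note that $M_{0}$ does not depend on $\epsilon$.

Put $v := P_{\leq 1}u$ and $w := P_{>1}u$. For $\omega \in \mathbb{S}^{d-1}$ let
\begin{equation*}
L_{\omega} := \partial_{t} + \omega \cdot \nabla, \qquad \np := \nabla - \omega(\omega \cdot \nabla), \qquad
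q_{\omega} := \frac12 (L_{\omega}v)^{2} + \frac12 |\np v|^{2} + \frac14 v^{4}.
\end{equation*}
Choose $\gamma$ with $\|\gamma\|_{L^{2}(\R)} = 1$ and with $\hat\gamma$ smooth, even, nonnegative and supported in $[-\frac1{16},\frac1{16}]$. Let $\chi(r) := \int_{-\infty}^{r}\gamma^{2}$. Then $0 \leq \chi \leq 1$, $\chi' \geq 0$, $\chi' \gtrsim 1$ on $[0,1]$, and $\hat\chi$ is supported in $[-\frac18,\frac18]$. The energy and the flux of $v$ are measured by
\begin{equation*}
\Phi(T) := \sup_{0 \leq t \leq T}E(v[t]) + \sup_{\omega \in \mathbb{S}^{d-1}, \, r \in \R} \int_{0}^{T}\!\!\int \chi'(x \cdot \omega - t - r) \, q_{\omega} \, dx \, dt.
\end{equation*}
We assume that
\begin{equation}
\Phi(T) \leq 4\epsilon^{2}, \qquad T^{\frac{3-d}{2}}\|w\|_{Z}^{2} \leq \delta^{2},
\label{Boot}
\end{equation}
and improve both inequalities as follows.
\begin{enumerate}
\item The flux bounds the products of $v$ and $\partial_{t}v$ with free waves (Section \ref{Sec:Bounds}).
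\item These bilinear bounds control the frequencies $M \geq \frac18$ of $u$ on all of $[0,T]$ (Subsection \ref{Sub:Long}).
\item That control bounds the variation of the energy, and the flux (Subsection \ref{Sub:Var}).
\end{enumerate}

\section{The flux bounds and the bilinear bounds}
\label{Sec:Bounds}

\subsection{The flux bounds}

Let $\Pi_{\omega,r}$ be the null plane $\{x \cdot \omega - t = r, \ 0 \leq t \leq T\}$. We parametrize it by $x = (t+r)\omega + y$, $y \in \omega^{\perp}$, and give it the measure $dt \, dy$. A \emph{weight} is a real function $a \in C([0,T];\mathcal{S}(\R^{d}))$, with spatial Fourier support in $\{|\xi| \leq 2\}$, such that for all $\omega$ and $r$
\begin{equation}
\|\np a\|_{L^{2}(\Pi_{\omega,r})} \leq \epsilon, \qquad \|a\|_{L^{4}(\Pi_{\omega,r})} \leq \epsilon^{\frac12}, \qquad \|a\|_{L^{\infty}_{t,x}} \leq \epsilon^{\frac12}.
\label{Weight}
\end{equation}
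The set $\WW$ of weights is invariant under spatial translations. By Minkowski's inequality, $P_{\leq M}\WW \subset C\WW$ uniformly in $M$.

\begin{prop}
\label{Prop:Weights}
If $\Phi(T) \leq 4\epsilon^{2}$, then $v$ and $\partial_{t}v$ belong to $C\WW$.
\end{prop}

\begin{proof}
Let $G$ have spatial Fourier support in $\{|\xi| \leq 2\}$. Then $G = \kappa * G$ and $\nabla G = \nabla\kappa * G$ for a fixed Schwartz function $\kappa$. For $p \in \{2,4\}$, Jensen's inequality gives
\begin{align*}
\|(G,\nabla G)\|_{L^{p}(\Pi_{\omega,r})}^{p}
&\lesssim \int_{\R} \langle r-r' \rangle^{-2}\|G\|_{L^{p}(\Pi_{\omega,r'})}^{p} \, dr' \\
&\lesssim \sup_{r'} \int_{0}^{T}\!\!\int \chi'(x \cdot \omega - t - r')|G|^{p} \, dx \, dt.
\end{align*}
So $L_{\omega}v$, $\np v$ and their spatial gradients are $O(\epsilon)$ in $L^{2}(\Pi_{\omega,r})$, while $v$ and $\nabla v$ are $O(\epsilon^{1/2})$ in $L^{4}(\Pi_{\omega,r})$. The energy bound and Bernstein's inequality give $|v| \lesssim \epsilon^{1/2}$ and $|\nabla_{t,x}v| \lesssim \epsilon$. This proves the claim for $v$. It also shows, by interpolation, that $L_{\omega}v$ is $O(\epsilon)$ in $L^{4}(\Pi_{\omega,r})$. The claim for $\partial_{t}v = L_{\omega}v - \omega \cdot \nabla v$ follows.
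\end{proof}

\begin{prop}
For all $a \in \WW$, $x \in \R^{d}$ and $\omega \in \mathbb{S}^{d-1}$,
\begin{equation}
\int_{0}^{T} a(t,x+t\omega)^{2} \, dt \lesssim \delta^{3}.
\label{Ray}
\end{equation}
\end{prop}

\begin{proof}
Let $g_{t}(y) := a(t,x+t\omega+y)$ for $y \in \omega^{\perp}$. This is the restriction of $a$ to a null plane.

If $d=2$, then $|g_{t}(0)|^{3} \leq 3\int g_{t}^{2}|\partial_{y}g_{t}| \, dy$. By Cauchy--Schwarz and \eqref{Weight} we get $\int_{0}^{T}|g_{t}(0)|^{3} \, dt \leq 3\epsilon^{2}$. Hence $\int_{0}^{T}g_{t}(0)^{2} \, dt \lesssim T^{1/3}\epsilon^{4/3} \leq \delta^{3}$.

If $d=3$, then $g_{t}$ is a function of two variables with frequencies at most $2$. We use Bernstein's inequality below the frequency $\rho := \epsilon^{A}$, and Cauchy--Schwarz on the Fourier side above it:
\begin{equation*}
g_{t}(0)^{2} \lesssim \rho\|g_{t}\|_{L^{4}}^{2} + \log(1/\rho)\|\nabla g_{t}\|_{L^{2}}^{2}.
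\end{equation*}
The time integral is $\lesssim \rho T^{1/2}\epsilon + \epsilon^{2}\log(1/\epsilon) \lesssim \epsilon = \delta^{3}$.
\end{proof}

\subsection{The bilinear bound for free waves}

Define
\begin{equation*}
\|f\|_{Y} := \sup_{a \in \WW}\|af\|_{L^{2}_{t,x}}.
\end{equation*}
This norm is monotone in $|f|$ and invariant under spatial translations, so spatial convolution with an integrable kernel is bounded on $Y$. Also $\|f\|_{Y} \leq \epsilon^{1/2}\|f\|_{L^{2}_{t,x}}$.

\begin{prop}
\label{Prop:Bil}
For $M \geq M_{0}$,
\begin{equation}
\|e^{\pm itD}g_{M}\|_{Y} \lesssim \delta^{\frac32}M^{\nu}\|g_{M}\|_{L^{2}}.
\label{Bil}
\end{equation}
\end{prop}

\begin{proof}
Fix $a \in \WW$. Since $a$ is real, it is enough to treat one sign. Let
\begin{equation*}
Uf(t,x) := \int e^{i(x \cdot \xi - t|\xi|)}f(\xi) \, d\xi.
\end{equation*}
Cover $\mathbb{S}^{d-1}$ by finitely many patches of angular diameter at most $1$, each a bi-Lipschitz image of $[0,1]^{d-1}$, and fix one patch $Q$. Let $B$ be the best constant in
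\begin{equation*}
\|a \, Uf\|_{L^{2}_{t,x}} \leq B\|f\|_{L^{2}}
\end{equation*}
among all $f$ supported in $\{M/2 \leq |\xi| \leq 2M, \ \xi/|\xi| \in Q\}$. It is finite because $a$ is bounded. We must show that $B^{2} \lesssim \delta^{3}M^{2\nu}$, and we do so by estimating $B$ in terms of itself.

A \emph{cap of size $\theta$} is the image in $Q$ of a dyadic cube of side $\theta$. For a cap $\tau$, let $f_{\tau}$ be the restriction of $f$ to $\{\xi/|\xi| \in \tau\}$. Let $\theta_{0}$ be the largest dyadic number in $(0,1]$ with $MT\theta_{0}^{2} \leq 1$. Up to a null set, $Q \times Q$ is the disjoint union of the products $\tau \times \tau'$ over two kinds of pairs:
\begin{itemize}
\item \emph{close pairs}, which are equal or touching caps of size $\theta_{0}$;
\item \emph{separated pairs}, which are caps of a common size $\theta \in [\theta_{0},1)$ that do not touch, but whose parents do.
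\end{itemize}
Each cap belongs to $O(1)$ pairs, and $\|a \, Uf\|_{L^{2}_{t,x}}^{2}$ is the sum over all pairs of
\begin{equation*}
I(\tau,\tau') := \int_{0}^{T}\!\!\int a^{2} \, Uf_{\tau} \, \overline{Uf_{\tau'}} \, dx \, dt.
\end{equation*}

\textbf{Case 1: close pairs.} Let $\tau$ have size $\theta_{0}$, pick $\omega \in \tau$, and put $G(t,x) := Uf_{\tau}(t,x+t\omega)$. On the support of $f_{\tau}$ we have $0 \leq |\xi| - \omega \cdot \xi \lesssim M\theta_{0}^{2} \leq T^{-1}$. By Plancherel's theorem,
\begin{equation*}
\Big\| \sup_{0 \leq t \leq T}|G| \Big\|_{L^{2}_{x}} \leq \|G(0)\|_{L^{2}} + \int_{0}^{T}\|\partial_{t}G\|_{L^{2}} \, dt \lesssim \|f_{\tau}\|_{L^{2}}.
\end{equation*}
Together with \eqref{Ray} this gives $\|a \, Uf_{\tau}\|_{L^{2}_{t,x}}^{2} \lesssim \delta^{3}\|f_{\tau}\|_{L^{2}}^{2}$. So the close pairs contribute $O(\delta^{3}\|f\|_{L^{2}}^{2})$.

\textbf{Case 2: separated pairs of size $\theta$.} In polar coordinates,
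\begin{equation*}
Uf_{\tau}(t,x) = \int_{\tau}\varphi_{\omega}(x \cdot \omega - t) \, d\omega, \qquad
\varphi_{\omega}(r) := \int_{0}^{\infty}e^{ir\rho}f(\rho\omega)\rho^{d-1} \, d\rho.
\end{equation*}
Plancherel's theorem in $r$ and Cauchy--Schwarz in $\omega$ give
\begin{equation}
\int_{\tau}\|\varphi_{\omega}\|_{L^{2}(\R)} \, d\omega \lesssim (M\theta)^{\frac{d-1}{2}}\|f_{\tau}\|_{L^{2}}.
\label{PW}
\end{equation}
Fix $\omega \in \tau$ and write $\xi^{\perp} := \xi - (\xi \cdot \omega)\omega$. On the support of $f_{\tau'}$ we have $|\xi^{\perp}| \sim M\theta$. Hence
\begin{equation*}
Uf_{\tau'} = \np \cdot Ug_{\omega}, \qquad g_{\omega} := \frac{-i\xi^{\perp}}{|\xi^{\perp}|^{2}}f_{\tau'}, \qquad \|g_{\omega}\|_{L^{2}} \lesssim (M\theta)^{-1}\|f_{\tau'}\|_{L^{2}}.
\end{equation*}
The operator $\np$ annihilates $\varphi_{\omega}(x \cdot \omega - t)$. Integrating by parts in $x$, we obtain
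\begin{equation*}
I(\tau,\tau') = -2\int_{\tau}\int_{0}^{T}\!\!\int \Big( \varphi_{\omega}(x \cdot \omega - t)\np a \Big) \cdot \Big( a \, \overline{Ug_{\omega}} \Big) \, dx \, dt \, d\omega.
\end{equation*}
The plane wave is constant on each $\Pi_{\omega,r}$, so by \eqref{Weight} the first factor has $L^{2}_{t,x}$ norm at most $\epsilon\|\varphi_{\omega}\|_{L^{2}(\R)}$. The second has norm at most $B\|g_{\omega}\|_{L^{2}}$, by the definition of $B$. With \eqref{PW} we get
\begin{equation*}
|I(\tau,\tau')| \lesssim \epsilon B(M\theta)^{\frac{d-3}{2}}\|f_{\tau}\|_{L^{2}}\|f_{\tau'}\|_{L^{2}}.
\end{equation*}

Summing over all pairs gives $B^{2} \lesssim \delta^{3} + \epsilon\Gamma B$, where $\Gamma := \sum_{\theta_{0} \leq \theta < 1}(M\theta)^{(d-3)/2}$. Therefore $B^{2} \lesssim \delta^{3} + \epsilon^{2}\Gamma^{2}$. Either the sum $\Gamma$ is empty or $\theta_{0} \sim (MT)^{-1/2}$. If $d=2$, then $\epsilon^{2}\Gamma^{2} \lesssim \epsilon^{2}(T/M)^{1/2} \lesssim \delta^{3}$ by \eqref{Delta}. If $d=3$, then $\epsilon^{2}\Gamma^{2} \lesssim \epsilon^{2}\log^{2}(2+MT) \lesssim \delta^{3}M^{1/2}$.
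\end{proof}

\subsection{The bilinear bound with a source term}

We gather the dispersive and the bilinear bounds in the norm
\begin{equation*}
\|f\|_{X_{M}} := \|f\|_{L^{\infty}_{t}L^{2}_{x}} + M^{\sigma-1}\|f\|_{Z_{*}} + \delta^{-1}M^{-\nu}\|f\|_{Y}.
\end{equation*}

\begin{prop}
\label{Prop:Lin}
Let $M \geq M_{0}$ and $\Box f_{M} = P_{M}(F + a_{1}G_{1} + a_{2}G_{2})$, with $a_{1},a_{2} \in \WW$. Then
\begin{equation*}
\|\vec f_{M}\|_{X_{M}} \lesssim \|\vec f_{M}(0)\|_{L^{2}} + M^{-\sigma}\|F\|_{Z_{*}'} + \delta M^{\nu-1}\|(G_{1},G_{2})\|_{L^{2}_{t,x}}.
\end{equation*}
\end{prop}

\begin{proof}
The free part is bounded by \eqref{Str1} and \eqref{Bil}. The components of the Duhamel part are linear combinations of terms $M^{-1}\mathcal{K}(F + a_{1}G_{1} + a_{2}G_{2})$, where
\begin{equation*}
\mathcal{K}H(t) := \int_{0}^{t}e^{\pm i(t-t')D}(M/D)^{l}P_{M}H(t') \, dt', \qquad l \in \{0,1\}.
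\end{equation*}
In view of \eqref{Str2}, it suffices to prove that for $a,b \in \WW$
\begin{gather}
\|\mathcal{K}(aG)\|_{L^{\infty}_{t}L^{2}_{x}} + M^{\sigma-1}\|\mathcal{K}(aG)\|_{Z_{*}} \lesssim \delta^{\frac32}M^{\nu}\|G\|_{L^{2}_{t,x}}, \label{K1} \\
\|b \, \mathcal{K}F\|_{L^{2}_{t,x}} \lesssim \delta^{\frac32}M^{\nu+1-\sigma}\|F\|_{Z_{*}'}, \label{K2} \\
\|b \, \mathcal{K}(aG)\|_{L^{2}_{t,x}} \lesssim \delta^{2}M^{2\nu}\|G\|_{L^{2}_{t,x}}. \label{K3}
\end{gather}
Suppose first that $\int_{0}^{t}$ is replaced by the integral over a fixed subinterval of $[0,T]$. Then the three bounds follow by composing \eqref{Str1}, \eqref{Bil} and their duals, and \eqref{K3} holds with $\delta^{3}$ in place of $\delta^{2}$. This already gives the $L^{\infty}_{t}L^{2}_{x}$ bound.

By the Christ--Kiselev lemma \cite{ck}, an integral operator that is bounded from $L^{p}_{t}$ to $L^{q}_{t}$, with values in Banach spaces and $p<q$, obeys the same bound up to a constant $C_{p,q}$ after truncation to $t'<t$. The cases $(p,q) = (2,4)$ and $(\frac43,2)$ give \eqref{K1} and \eqref{K2}.

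For \eqref{K3}, bisect $[0,T]$ repeatedly until the intervals have length at most $1$. This takes $O(\log(2+T))$ generations. The region $\{t'<t\}$ is the union of the squares $\{t' \in J_{\mathrm{left}}, \ t \in J_{\mathrm{right}}\}$, one for each bisected interval $J$, and of the triangles over the final intervals. The intervals of one generation are disjoint, so their squares together give an operator of norm $O(\delta^{3}M^{2\nu})$. The triangles give an operator of norm $O(\|a\|_{L^{\infty}}\|b\|_{L^{\infty}}) = O(\epsilon)$. Now \eqref{K3} follows from \eqref{Delta}.
\end{proof}

\section{Preliminaries}
\label{Sec:Prelim}

The following comparison between $\EE_{N}$ and the Sobolev norms is standard in the $I$-method.

\begin{prop}
Let $u$ solve \eqref{NLW} with data in $C^{\infty}_{c}(\R^{d})$, and let $\Lambda := 1 + \|u[0]\|_{\HH^{s}}$. For all $N \geq 1$ and $T>0$,
\begin{gather}
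\EE_{N}(u[0]) \lesssim \Lambda^{4}N^{2(1-s)}, \label{Init} \\
\sup_{0 \leq t \leq T}\|u[t]\|_{\HH^{s}} \lesssim \Lambda + (1+T)\sup_{0 \leq t \leq T}\EE_{N}(u[t])^{\frac12}. \label{Final}
\end{gather}
\end{prop}

\begin{proof}
The quadratic terms in \eqref{Init} are handled by Plancherel's theorem. The embedding $H^{d/4} \subset L^{4}$ gives $\|P_{\leq N}u(0)\|_{L^{4}}^{4} \lesssim \Lambda^{4}N^{\max(d-4s,0)}$, and $d-4s \leq 2-2s$ in our range. For \eqref{Final}, note that $\|u[t]\|_{\HH^{s}} \lesssim \|P_{\leq N}u(t)\|_{L^{2}} + \EE_{N}(u[t])^{1/2}$, and bound the first term by integrating $\partial_{t}P_{\leq N}u$ in time.
\end{proof}

\section{Global existence for $s > \frac{d-1}{4}$}
\label{Sec:Global}

In Subsections \ref{Sub:Long} and \ref{Sub:Var}, $u$ is as in Proposition \ref{Prop:Main}, $\epsilon$ is small, and \eqref{Boot} holds.

\subsection{Long-time boundedness}
\label{Sub:Long}

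Let $x_{M} := \|\vec u_{M}\|_{X_{M}}$ and
\begin{equation*}
\Sigma_{k} := \Big( \sum_{M \geq 8^{-k}}M^{2s}x_{M}^{2} \Big)^{\frac12}, \qquad 0 \leq k \leq k_{0}+1.
\end{equation*}
These numbers are finite because $u$ is smooth and compactly supported in $x$.

\begin{prop}
\label{Prop:Long}
We have $\Sigma_{1} \lesssim \epsilon$.
\end{prop}

\begin{proof}
Let $M \geq 8M_{0}$. Write $\tilde f := P_{\leq M/16}f$ and $g := u - \tilde u = \sum_{M' \geq M/8}u_{M'}$. Since $P_{M}(\tilde u^{3}) = 0$,
\begin{equation*}
\Box u_{M} = -P_{M}\big( g \, (u^{2} + u\tilde u + \tilde u^{2}) \big) = P_{M}\big( \vartheta g \, (v^{2} + \tilde v^{2} + w^{2} + \tilde w^{2}) \big)
\end{equation*}
for some measurable function $\vartheta = O(1)$. By Proposition \ref{Prop:Weights}, $v$ and $\tilde v$ are in $C\WW$. We apply Proposition \ref{Prop:Lin} with $G_{1} = \vartheta gv$, $G_{2} = \vartheta g\tilde v$ and $F = \vartheta g(w^{2} + \tilde w^{2})$. By \eqref{Interp}, \eqref{Holder} and \eqref{Boot},
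\begin{equation*}
\|G_{i}\|_{L^{2}_{t,x}} \lesssim \|g\|_{Y} \lesssim \delta\sum_{M' \geq M/8}(M')^{\nu}x_{M'}, \qquad
\|F\|_{Z_{*}'} \lesssim \delta^{2}\sum_{M' \geq M/8}(M')^{\sigma}x_{M'}.
\end{equation*}
Since $\nu \leq \sigma$ and $M^{2\nu-1} \lesssim 1$, it follows that
\begin{equation*}
x_{M} \lesssim \|\vec u_{M}(0)\|_{L^{2}} + \delta^{2}\sum_{M' \geq M/8}\Big( \frac{M'}{M} \Big)^{\sigma}x_{M'}.
\end{equation*}
The hypothesis on the data gives $\sum_{M \geq M_{0}}M^{2s}\|\vec u_{M}(0)\|_{L^{2}}^{2} \lesssim \epsilon^{2}$. As $s > \sigma$, Young's inequality for sequences yields
\begin{equation}
\Sigma_{k} \lesssim \epsilon + \delta^{2}\Sigma_{k+1}, \qquad 0 \leq k \leq k_{0}.
\label{Rec}
\end{equation}

A crude bound starts the recurrence. If $M_{0} \leq M \leq \frac12$, then $u_{M} = P_{M}v$, so $\|\vec u_{M}\|_{L^{\infty}_{t}L^{2}_{x}} \lesssim \epsilon$ by \eqref{Boot}. Bernstein's inequality, H\"older's inequality in time and $\epsilon^{1/2} \leq \delta$ then give $x_{M} \lesssim (1+T)^{1/2}\epsilon \lesssim \epsilon^{1-A}$. Using \eqref{Rec} with $k=0$, we find
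\begin{equation*}
\Sigma_{k_{0}+1} \lesssim \epsilon^{1-A} + \Sigma_{0} \lesssim \epsilon^{1-A} + \delta^{2}\Sigma_{k_{0}+1},
\end{equation*}
and so $\Sigma_{k_{0}+1} \lesssim \epsilon^{1-A}$. Finally \eqref{Rec} with $k = 1,\dots,k_{0}$ gives $\Sigma_{1} \lesssim \epsilon + \delta^{2k_{0}}\epsilon^{1-A} \lesssim \epsilon$.
\end{proof}

\subsection{Variation of the energy and estimate of the flux}
\label{Sub:Var}

\begin{prop}
\label{Prop:Var}
We have $\Phi(T) \leq 2\epsilon^{2} + C\delta^{2}\epsilon^{2}$.
\end{prop}

\begin{proof}
Write $P := P_{\leq 1}$, so that
\begin{equation*}
\Box v + v^{3} = \mathcal{R} := v^{3} - P(u^{3}).
\end{equation*}
The energy density $e$ of $v$ satisfies $\partial_{t}e = \nabla \cdot (\partial_{t}v\nabla v) + \partial_{t}v \, \mathcal{R}$ and $e + \partial_{t}v \, \omega \cdot \nabla v = q_{\omega}$. Hence, for $\psi(t,x) := \chi(x \cdot \omega - t - r)$,
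\begin{equation*}
\frac{d}{dt}\int \psi e \, dx + \int \chi'(x \cdot \omega - t - r) \, q_{\omega} \, dx = \int \psi \, \partial_{t}v \, \mathcal{R} \, dx.
\end{equation*}
For $\psi := 1$ the same identity holds without the second term. Since $0 \leq \psi \leq 1$ and $E(v[0]) \leq \epsilon^{2}$, it suffices to show that
\begin{equation}
\int_{0}^{T}\left| \int \psi \, \partial_{t}v \, \mathcal{R} \, dx \right| dt \lesssim \delta^{2}\epsilon^{2}
\label{Goal}
\end{equation}
whenever $|\psi| \leq 1$ and $\psi$ has spatial Fourier support in $\{|\xi| \leq \frac18\}$.

Let $\ell := P_{\leq 1/16}u$, which has frequencies at most $\frac18$, and let $h := u - \ell = \sum_{M \geq 1/8}u_{M}$. Then $v = \ell + Ph$ and $w = h - Ph$. Since $\ell = P_{\leq 1/16}v$, both $\ell$ and $\partial_{t}\ell$ are in $C\WW$. Proposition \ref{Prop:Long}, \eqref{Interp} and $s > \sigma > \nu$ give
\begin{equation}
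\|(h,Ph,w,\partial_{t}Ph)\|_{Y} \lesssim \delta\epsilon, \qquad \|(h,Ph,w)\|_{Z} + \|\partial_{t}Ph\|_{Z_{*}} \lesssim \epsilon.
\label{High}
\end{equation}
For $\partial_{t}Ph$ we used that only the frequencies $\frac18 \leq M \leq 2$ contribute. In \eqref{Goal} we split $\partial_{t}v = \partial_{t}Ph + \partial_{t}\ell$.

\textbf{Case 1: the term $\partial_{t}Ph$.} As $P(\ell^{3}) = \ell^{3}$, we have $\mathcal{R} = (v^{3} - \ell^{3}) - P(u^{3} - \ell^{3})$. Moreover
\begin{equation*}
|v^{3} - \ell^{3}| + |u^{3} - \ell^{3}| \lesssim H_{1}(\ell^{2} + v^{2} + w^{2}), \qquad H_{1} := |h| + |Ph|.
\end{equation*}
Let $H_{2} := |\partial_{t}Ph| + |\check\phi| * |\partial_{t}Ph|$, where $\check\phi$ is the kernel of $P$. After moving $P$ onto $\psi \, \partial_{t}Ph$, we bound the contribution of this term by a constant times
\begin{align*}
\int_{0}^{T}\!\!\int H_{1}H_{2}(\ell^{2} + v^{2} + w^{2}) \, dx \, dt
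&\lesssim \|H_{1}\|_{Y}\|H_{2}\|_{Y} + T^{\frac{3-d}{2}}\|w\|_{Z}^{2}\|H_{1}\|_{Z}\|H_{2}\|_{Z_{*}} \\
&\lesssim \delta^{2}\epsilon^{2}.
\end{align*}

\textbf{Case 2: the term $\partial_{t}\ell$.} The function $\psi \, \partial_{t}\ell$ has frequencies at most $\frac14$, so it is fixed by $P$. We may therefore replace $\mathcal{R}$ by
\begin{equation*}
v^{3} - u^{3} = -3\ell^{2}w - 3(v+\ell)(Ph)w - 3vw^{2} - w^{3}.
\end{equation*}
The first term contributes nothing, because $\psi \, \ell^{2}\partial_{t}\ell$ has frequencies at most $\frac12$ and $w$ has frequencies at least $1$. By Cauchy--Schwarz, the next two contribute
\begin{equation*}
O\big( \|Ph\|_{Y}\|w\|_{Y} + \|w\|_{Y}^{2} \big) = O(\delta^{2}\epsilon^{2}).
\end{equation*}
It remains to bound $\int_{0}^{T}\!\int |\partial_{t}\ell||w|^{3}$. If $d=3$, this is $\lesssim \|w\|_{Y}\|w\|_{Z}^{2} \lesssim \delta\epsilon^{3} \leq \delta^{2}\epsilon^{2}$. If $d=2$, we use
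\begin{equation*}
\|u_{M}\|_{L^{4}_{t,x}} \leq T^{\frac18}\|u_{M}\|_{L^{\infty}_{t}L^{2}_{x}}^{\frac12}\|u_{M}\|_{Z_{*}}^{\frac12} \lesssim T^{\frac18}M^{\frac38-s}\epsilon \leq T^{\frac18}M^{\frac18}\epsilon \qquad (M \geq 2).
\end{equation*}
Pairing the weight with the highest frequency, we get
\begin{align*}
\int_{0}^{T}\!\!\int |\partial_{t}\ell||w|^{3} \, dx \, dt
&\lesssim \sum_{M_{1} \geq M_{2} \geq M_{3} \geq 2}\|u_{M_{1}}\|_{Y}\|u_{M_{2}}\|_{L^{4}_{t,x}}\|u_{M_{3}}\|_{L^{4}_{t,x}} \\
&\lesssim \delta T^{\frac14}\epsilon^{3}\sum_{M_{1} \geq 2}M_{1}^{\frac14-s} \lesssim \delta^{2}\epsilon^{2},
\end{align*}
since $T^{1/4}\epsilon \leq \delta^{3/2}$ by \eqref{Delta}. This proves \eqref{Goal}.
\end{proof}

\subsection{The continuity argument and global well-posedness}
\label{Sub:End}

\begin{proof}[Proof of Proposition \ref{Prop:Main}]
Both quantities in \eqref{Boot} are continuous in $T$. For the flux this holds because $0 \leq q_{\omega} \leq 2e$, which makes the integrals Lipschitz in $T$ uniformly in $\omega$ and $r$. At $T=0$ the first quantity is at most $\epsilon^{2}$ and the second vanishes.

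Suppose that \eqref{Boot} holds for some $T \leq \epsilon^{-A}$. If $\epsilon_{0}$ is small enough, Proposition \ref{Prop:Var}, \eqref{High} and \eqref{Delta} give
\begin{equation*}
\Phi(T) \leq 3\epsilon^{2}, \qquad T^{\frac{3-d}{2}}\|w\|_{Z}^{2} \leq C\delta^{3} \leq \tfrac12\delta^{2}.
\end{equation*}
So \eqref{Boot} holds with $T = \epsilon^{-A}$. On this interval $\EE_{1}(u[t]) \lesssim \Phi(T) + \Sigma_{1}^{2} \lesssim \epsilon^{2}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Thm:Main} and \ref{Thm:Other}]
Now $T>0$ is arbitrary. By time reversal we consider only $t \geq 0$.

\emph{Smooth data on $\R^{d}$.} Let $u$ have data in $C^{\infty}_{c}(\R^{d})$, and let $\alpha := s - \frac{d-2}{2} \in (0,1)$. Choose $A$ as in Proposition \ref{Prop:Main} with $A\alpha > 1$. For $d=2$ this is possible precisely because $s > \frac14$. The function $u^{N}(t,x) := N^{-1}u(t/N,x/N)$ solves \eqref{NLW}, and
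\begin{equation*}
\EE_{1}(u^{N}[Nt]) = N^{d-4}\EE_{N}(u[t]).
\end{equation*}
By \eqref{Init}, $\EE_{1}(u^{N}[0]) \leq \epsilon^{2}$ with $\epsilon := C_{1}\Lambda^{2}N^{-\alpha}$. The conditions $\epsilon \leq \epsilon_{0}$ and $NT \leq \epsilon^{-A}$ read
\begin{equation*}
N^{\alpha} \geq C_{1}\Lambda^{2}/\epsilon_{0}, \qquad N^{A\alpha-1} \geq (C_{1}\Lambda^{2})^{A}T.
\end{equation*}
They hold for $N = C_{2}(\Lambda+T)^{K_{1}}$, with $C_{2}$ and $K_{1}$ depending only on $d$ and $s$. Proposition \ref{Prop:Main} then gives $\EE_{N}(u[t]) \lesssim \Lambda^{4}N^{2(1-s)}$ on $[0,T]$, and \eqref{Final} gives \eqref{Poly}.

\emph{Smooth data on $\T^{d}$.} Regard $u$ as a periodic solution on $\R^{d}$. Let $R := T+20$, and let $u^{\sharp}$ be the solution with data $\phi(x/R)u[0]$. A partition of unity at unit scale shows that
\begin{equation*}
\|u^{\sharp}[0]\|_{\HH^{s}(\R^{d})} \lesssim R^{d}\|u[0]\|_{\HH^{s}(\T^{d})}.
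\end{equation*}
By finite speed of propagation, $u^{\sharp} = u$ for $|x| \leq 20$ and $0 \leq t \leq T$. This ball contains a neighborhood of $[-\pi,\pi]^{d}$, so $\|u[t]\|_{\HH^{s}(\T^{d})} \lesssim \|u^{\sharp}[t]\|_{\HH^{s}(\R^{d})}$. Thus \eqref{Poly} holds on $\T^{d}$, with a larger $K$.

\emph{General data.} Approximate $u[0]$ in $\HH^{s}$ by smooth data, compactly supported in the Euclidean case. By \eqref{Poly} the corresponding solutions stay in a fixed ball of $\HH^{s}$ on $[0,T]$. Hence Proposition \ref{Prop:Local} applies on each interval of a fixed finite partition of $[0,T]$. It shows, one interval after another, that these solutions converge in $S^{s}$. The limit is the solution with data $u[0]$, and it satisfies \eqref{Poly}. The same iteration gives the Lipschitz dependence.
\end{proof}

\section{Norm inflation for $s \leq \frac14$}
\label{Sec:Ill}

In this section we work on $\T^{2}$, so $\sigma = \frac14$, and the time interval is $[0,\frac12]$. We write $f = \sum_{k}\hat f(k)e^{ik \cdot x}$. The data will be a single wave packet of frequency $2^{L}$. Its cube deposits a comparable amount of $\HH^{1/4}$ norm at each of about $L$ lower dyadic frequencies.

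\subsection{The first iterate}

Let $L$ be a large integer and $M := 2^{L}$. Define
\begin{gather*}
\Omega := \{n \in \mathbb{Z}^{2} : M \leq |n_{1}| \leq 4M, \ n_{2}^{2} \leq M\}, \\
z(t,x) := M^{-1}\sum_{n \in \Omega}e^{i(n \cdot x - \operatorname{sgn}(n_{1})|n|t)}.
\end{gather*}
This is a real free wave with $\|z[0]\|_{\HH^{s}} \sim M^{s-1/4}$ for every $s$. By \eqref{Str3}, $\|z\|_{(j)} \lesssim 1$. Also $\Delta_{j}z = 0$ unless $L \leq j \leq L+3$, and hence $\|z\|_{Z} \lesssim 1$. Let $y$ solve $\Box y = z^{3}$ with $y[0] = 0$.

\begin{prop}
\label{Prop:Iter}
There is an absolute constant $j_{0} \geq 1$ such that, uniformly in large $L$,
\begin{equation*}
|\partial_{t}\hat y(\tfrac12,0)| \gtrsim 1, \qquad \|\Delta_{j}y[\tfrac12]\|_{\HH^{1/4}} \gtrsim 1 \quad \text{for } j_{0} \leq j \leq L-2.
\end{equation*}
\end{prop}

\begin{proof}
Let $k \in \mathbb{Z}^{2}$ satisfy $k_{2}^{2} \leq k_{1} \leq M/2$. There are $\gtrsim M^{3}$ triples $(n,n',n'') \in \Omega^{3}$ with sum $k$. Indeed, if $n_{1},n_{1}' \in [M,2M]$ and $|n_{2}|,|n_{2}'| \leq \sqrt{M}/8$, then $k-n-n' \in \Omega$.

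For $n \in \Omega$ we have $\big|\operatorname{sgn}(n_{1})|n| - n_{1}\big| \leq \frac12$, and likewise $0 \leq |k| - k_{1} \leq \frac12$. So each triple contributes to $e^{i|k|t}\widehat{z^{3}}(t,k)$ a term $M^{-3}e^{it\beta}$ with $|\beta| \leq 2$. For $0 \leq t \leq \frac12$ its real part is at least $M^{-3}\cos 1$. Hence
\begin{equation*}
\big| (\partial_{t} - i|k|)\hat y(\tfrac12,k) \big| = \left| \int_{0}^{1/2}e^{i|k|t}\widehat{z^{3}}(t,k) \, dt \right| \gtrsim 1.
\end{equation*}
The case $k=0$ is the first claim. The symbol of $\Delta_{j}$ is at least $\frac12$ on an annulus $2^{j} \leq |k| \leq (1+c)2^{j}$. For $j_{0} \leq j \leq L-2$, this annulus contains $\gtrsim 2^{3j/2}$ of the points $k$ above. Each of them contributes $\gtrsim 2^{-3j/2}$ to $\|\Delta_{j}y[\frac12]\|_{\HH^{1/4}}^{2}$.
\end{proof}

\subsection{Estimate of the remainder}

The $\HH^{1/4}$ norm adds up the dyadic pieces in $\ell^{2}$, whereas the norm that controls the nonlinearity adds them up in $\ell^{3}$:
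\begin{equation}
\|f\|_{Z}^{3} \lesssim \sum_{j \geq 0}\|f\|_{(j)}^{3}.
\label{L3}
\end{equation}
To prove this, expand $\|f\|_{Z}^{3} = \|f^{3}\|_{L^{4}_{t}L^{1}_{x}}$. Place the lowest frequency in $Z_{*}$ and the other two in $L^{\infty}_{t}L^{2}_{x}$. The result is at most a constant times
\begin{equation*}
\sum_{j_{1} \geq j_{2} \geq j_{3}}2^{-\frac{j_{1}-j_{3}}{4}}2^{-\frac{j_{2}-j_{3}}{4}}\|f\|_{(j_{1})}\|f\|_{(j_{2})}\|f\|_{(j_{3})},
\end{equation*}
and H\"older's inequality for sequences gives \eqref{L3}.

Let $\mu>0$ be a small constant and $\eta := \mu^{1/2}L^{-1/6}$. Let $u$ be the smooth solution of \eqref{NLW} with $u[0] = \eta z[0]$.

\begin{prop}
\label{Prop:Rem}
If $\mu$ is small enough, then $\|u - \eta z + \eta^{3}y\|_{(j)} \lesssim \mu\eta^{3}$, with a constant independent of $j$, $L$ and $\mu$.
\end{prop}

\begin{proof}
Let $f := u - \eta z$, so that $\Box f = -u^{3}$ and $f[0] = 0$. Assume that $\|f\|_{Z} \leq \eta$ on an interval $[0,T] \subset [0,\frac12]$. Then $\|u\|_{Z} \lesssim \eta$. By \eqref{Str3}, \eqref{Holder} and \eqref{Tri},
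\begin{equation}
\|f\|_{(j)} \lesssim \min\Big( \eta^{3}, \ \eta^{2}\sum_{k \geq j-3}\|u\|_{(k)} \Big).
\label{Fj}
\end{equation}
The number $S := \sup_{j}2^{j-L}\|u\|_{(j)}$ is finite because $u$ is smooth. By \eqref{Fj}, $S \lesssim \eta + \eta^{2}S$, so $S \lesssim \eta$. Inserting this in \eqref{Fj} gives $\|f\|_{(j)} \lesssim \eta^{3}\min(1,2^{L-j})$. Then \eqref{L3} gives
\begin{equation*}
\|f\|_{Z} \lesssim \eta^{3}L^{\frac13} = \mu\eta.
\end{equation*}
For small $\mu$ this improves the assumption, so by continuity it holds on $[0,\frac12]$. Finally $\Box(f + \eta^{3}y) = (\eta z)^{3} - u^{3}$, whose $Z_{*}'$ norm is $\lesssim \eta^{2}\|f\|_{Z} \lesssim \mu\eta^{3}$. We conclude by \eqref{Str3}.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Ill}}

Fix $\mu$ so small that the error in Proposition \ref{Prop:Rem} is at most half of the lower bounds that Proposition \ref{Prop:Iter} gives for $\eta^{3}y$. From now on constants may depend on $\mu$. Since $\Delta_{j}z = 0$ for $j<L$, we get
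\begin{equation}
|\partial_{t}\hat u(\tfrac12,0)| \gtrsim \eta^{3} \sim L^{-\frac12}, \qquad
\sum_{j=j_{0}}^{L-2}\|\Delta_{j}u[\tfrac12]\|_{\HH^{1/4}}^{2} \gtrsim \eta^{6}L \sim 1.
\label{Lower}
\end{equation}
For a positive integer $\lambda$, the function $u^{(L)}(t,x) := \lambda u(\lambda t,\lambda x)$ is a solution on $\T^{2}$. This rescaling multiplies the $\HH^{s}$ norm of the nonzero modes by a factor comparable to $\lambda^{1+s}$, and it multiplies the mean of $\partial_{t}u$ by $\lambda^{2}$. In particular
\begin{equation*}
\|u^{(L)}[0]\|_{\HH^{s}} \sim \lambda^{1+s}L^{-\frac16}2^{L(s-\frac14)}.
\end{equation*}
Let $t_{L} := 1/(2\lambda)$.
\begin{itemize}
\item If $s < \frac14$, take $\lambda := L$. The data tend to $0$, and the first bound in \eqref{Lower} gives $\|u^{(L)}[t_{L}]\|_{\HH^{s}} \gtrsim L^{3/2}$.
\item If $s = \frac14$, take $\lambda := \lfloor L^{1/10} \rfloor$. The data have norm $O(L^{-1/24})$, and the second bound in \eqref{Lower} gives $\|u^{(L)}[t_{L}]\|_{\HH^{1/4}} \gtrsim L^{1/8}$.
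\end{itemize}
In both cases $t_{L} \to 0$. \qed

\appendix

\section{The local theory}
\label{App}

The following result is well known (compare \cite{linsog}). We include the short proof in the spaces used above.

\begin{prop}
\label{Prop:Local}
Let $s > \sigma$ and $R>0$, and work on $\R^{d}$ or $\T^{d}$. There is $T = T(s,R) \in (0,1]$ such that, whenever $\|u[0]\|_{\HH^{s}} \leq R$, equation \eqref{NLW} has a unique solution in $S^{s}$ on $[0,T]$. The solution map is Lipschitz from this ball to $S^{s}$.
\end{prop}

\begin{proof}
Bernstein's inequality and H\"older's inequality in time give $\|\Delta_{j}f\|_{Z} \lesssim T^{1/12}2^{j/4}\|f\|_{(j)}$ for $T \leq 1$. Combining this with \eqref{Str3}, we get
\begin{equation*}
\|f\|_{Z} \lesssim \sum_{j \geq 0}\min(1,T^{\frac1{12}}2^{\frac j4}) \, 2^{-j(s-\sigma)}\|f\|_{S^{s}} \lesssim T^{c}\|f\|_{S^{s}}
\end{equation*}
for some $c = c(s)>0$. If $\Box f = f_{1}f_{2}f_{3}$, then \eqref{Str3}, \eqref{Tri} and Young's inequality for sequences yield
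\begin{equation*}
\|f\|_{S^{s}} \lesssim \|f[0]\|_{\HH^{s}} + T^{2c}\|f_{1}\|_{S^{s}}\|f_{2}\|_{S^{s}}\|f_{3}\|_{S^{s}}.
\end{equation*}
Existence and Lipschitz dependence follow from the contraction principle when $T^{2c}R^{2}$ is small. The same estimate, applied to the difference of two solutions on short intervals, gives uniqueness in $S^{s}$.
\end{proof}

\end{document}
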